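\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[breaklinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\pr}[2]{\left\langle #1,#2\right\rangle}

\begin{document}
\title[The Lambert series in Ramanujan's formula for $\zeta(2m+1)$]{Irrationality of infinitely many of the Lambert series in Ramanujan's formula for $\zeta(2m+1)$}
\author{Claude}
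\date{Autonomous unpublished manuscript}

\begin{abstract}
The formula of Lerch and Ramanujan shows that, for each $k\geq 0$, at least one of $\zeta(4k+3)$ and $\lambda_k=\sum_{n\geq1}n^{-4k-3}/(e^{2\pi n}-1)$ is transcendental. It leaves open the possibility that every $\lambda_k$ is rational. We prove that $\lambda_0,\dots,\lambda_s$ span a rational vector space of dimension at least $cs^{1/3}/(\log s)^{2/3}$, so that infinitely many of these series are irrational. Two generalizations are given. The first concerns Ramanujan's formula at an arbitrary algebraic point of the upper half-plane, over an arbitrary number field containing that point. The second is a measure of simultaneous rational approximation. The proofs regard Ramanujan's formula as the restriction of a function of two variables to a line of non-real slope, and rest on a zero estimate obtained from multiplier ideals.
\end{abstract}
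\maketitle

\section{Introduction}\label{intro}
Euler's evaluation of $\zeta(2m)$ as a rational multiple of $\pi^{2m}$ settles the arithmetic nature of the even zeta values. Progress on the odd ones began with Ap\'ery's proof \cite{apery} that $\zeta(3)$ is irrational. Ball and Rivoal \cite{br} showed that the odd zeta values span an infinite-dimensional space over $\Q$, and Fischler \cite{fischler} showed that those up to $\zeta(s)$ span a space of dimension $\gg\sqrt{s/\log s}$. Recently Fauzan \cite{fauzan} proved the irrationality of $\zeta(5)$; see also Davidson \cite{davidson}. Building on his method, Fischler, Lai, Sprang and Zudilin \cite{flsz} found $\gg\sqrt{s\log\log s/\log s}$ irrational odd zeta values up to $\zeta(s)$.

The nearest substitute for Euler's formula at odd integers is due to Ramanujan. For $\tau$ in the upper half-plane $\HH$ and $m\geq1$, put
\begin{equation}\label{defG}
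E_m(\tau):=\sum_{n=1}^{\infty}\frac{n^{-2m-1}}{e^{-2\pi in\tau}-1},\qquad
G_m(\tau):=E_m(\tau)-\tau^{2m}E_m(-1/\tau).
\end{equation}
The Lambert series $E_m$ is an Eichler integral of the Eisenstein series of weight $2m+2$. In the form given by Grosswald \cite{grosswald}, Ramanujan's formula reads
\begin{equation}\label{raman}
G_m(\tau)=\frac{\tau^{2m}-1}{2}\,\zeta(2m+1)+\frac{(2\pi i)^{2m+1}}{2\tau}\sum_{j=0}^{m+1}\frac{B_{2j}B_{2m+2-2j}}{(2j)!\,(2m+2-2j)!}\,\tau^{2j},
\end{equation}
where the $B_{2j}$ are Bernoulli numbers. Its history is told in \cite{bs}. At $\tau=i$ and $m=2k+1$ it becomes Lerch's formula \cite{lerch}
\begin{equation}\label{lerchf}
\zeta(4k+3)+2\lambda_k=c_k\pi^{4k+3},\qquad \lambda_k:=\sum_{n=1}^{\infty}\frac{1}{n^{4k+3}(e^{2\pi n}-1)},
\end{equation}
with positive rational numbers $c_k$, the first of which is $c_0=7/180$.

The arithmetic information drawn from such identities has usually taken the form of an alternative. Thus \eqref{lerchf} shows that $\zeta(4k+3)$ and $\lambda_k$ cannot both be algebraic. Gun, Murty and Rath \cite{gmr} proved that, for fixed $m$, the number $G_m(\tau)$ is transcendental for all but finitely many algebraic $\tau\in\HH$, but their argument does not locate the exceptions. Dixit and Gupta \cite{dg} found a Ramanujan-type formula for $\zeta^2(2m+1)$. From a generalization of it they obtained a similar alternative, between the irrationality of $\zeta(5)$ and that of a series of Bessel functions, and they asked for applications of their identities to transcendental number theory.

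What can be said about the series in these alternatives? We take up this question for the classical series \eqref{defG} and \eqref{lerchf}. The results on odd zeta values quoted above do not help. Indeed, if every $\lambda_k$ were rational, then the numbers $\zeta(4k+3)$ would all be transcendental and linearly independent. One has to rule out relations between $\zeta(4k+3)$ and $\pi^{4k+3}$, and to do so with no information about the values $\zeta(4k+1)$.

A recent preprint \cite{announce} announces the algebraic independence of the odd zeta values jointly with other constants. Their algebraic independence over $\Q(\pi)$ would imply the transcendence and linear independence of all the $\lambda_k$. We have not verified that preprint and make no use of it, and algebraic independence alone would not give the approximation measure in Theorem \ref{approx} below. Apart from this announcement, we know of no earlier result which implies that even one $\lambda_k$ is irrational.

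\section{New results}\label{results}
Our main result on Lerch's series is the following.

\begin{theorem}\label{main}
There is an absolute constant $c>0$ such that, for all sufficiently large $s$,
\begin{equation*}
\dim_{\Q}\left(\Q\lambda_0+\Q\lambda_1+\dots+\Q\lambda_s\right)\geq c\,\frac{s^{1/3}}{(\log s)^{2/3}}.
\end{equation*}
In particular, $\sum_{n=1}^{\infty}n^{-4k-3}/(e^{2\pi n}-1)$ is irrational for infinitely many $k\geq0$.
\end{theorem}

We generalize this in two ways. In the first, the point $i$ is replaced by any algebraic point of $\HH$. In contrast with the theorem of Gun, Murty and Rath, the weight varies and no point is excluded.

\begin{theorem}\label{general}
There is an absolute constant $c>0$ with the following property. Let $K\subset\CC$ be a number field of degree $D$, let $\tau\in K\cap\HH$, and let $s\geq4$. If $d$ is the dimension of the $K$-vector space spanned by $G_1(\tau),\dots,G_s(\tau)$, then
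\begin{equation*}
D^2(d+2)^3\geq c\,\frac{s}{(\log s)^2}.
\end{equation*}
\end{theorem}

In Ramanujan's own notation, this gives the next statement.

\begin{corollary}\label{alphabeta}
Let $\alpha,\beta>0$ with $\alpha\beta=\pi^2$, and suppose that $\alpha/\pi$ is algebraic. Then the numbers
\begin{equation*}
\sum_{n=1}^{\infty}\frac{n^{-2m-1}}{e^{2\alpha n}-1}-\left(-\frac{\alpha}{\beta}\right)^{m}\sum_{n=1}^{\infty}\frac{n^{-2m-1}}{e^{2\beta n}-1}\qquad(m\geq1)
\end{equation*}
span an infinite-dimensional space over every number field.
\end{corollary}

At the other elliptic point of the modular group we again obtain single Lambert series.

\begin{corollary}\label{rho}
For large $s$, the numbers
\begin{equation*}
\sum_{n=1}^{\infty}\frac{1}{n^{2m+1}\big((-1)^ne^{\pi\sqrt3\,n}-1\big)}\qquad(1\leq m\leq s,\ 3\nmid m)
\end{equation*}
span a space of dimension $\gg s^{1/3}/(\log s)^{2/3}$ over $\Q$.
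\end{corollary}

The uniformity in $K$ has the following consequence.

\begin{corollary}\label{degree}
Let $\tau\in\HH$ and $s\geq4$. Either one of $\tau,G_1(\tau),\dots,G_s(\tau)$ is transcendental, or these numbers generate a field of degree $\gg\sqrt s/\log s$, with an absolute implied constant.
\end{corollary}

The second generalization of Theorem \ref{main} replaces exact relations by approximate ones. Let $\|x\|$ denote the distance from $x\in\R$ to the nearest integer.

\begin{theorem}\label{approx}
There is an absolute constant $C$ such that, for every sufficiently large $s$ and every integer $q\geq q_0(s)$,
\begin{equation*}
\max_{0\leq k\leq s}\|q\lambda_k\|>q^{-C(\log s)^{2/3}/s^{1/3}}.
\end{equation*}
\end{theorem}

\begin{remark}
Thus the exponent of simultaneous rational approximation to $(\lambda_0,\dots,\lambda_s)$ tends to $1$, the least possible limit, as $s\to\infty$. Theorem \ref{approx} contains Theorem \ref{main}, by Dirichlet's approximation theorem.
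\end{remark}

The idea of the proofs is as follows. We never separate $\zeta(2m+1)$ from $\pi^{2m+1}$. By \eqref{raman}, the generating function of the numbers $G_m(\tau)$ is the restriction to the line $(x,\tau x)$ of a meromorphic function $F(t_1,t_2)$ which changes by a rational function under translation by $\Z^2$. The same numbers therefore reappear, at every lattice point, in the derivatives of $F$ in the direction $(1,\tau)$. A square of side $n$ provides about $sn^2$ such derivatives, whereas a holomorphic function is determined on that square, up to an error $2^{-N}$, by about $N^2$ Taylor coefficients. If the $G_m(\tau)$ were too well approximable, this surplus would produce a partial differential-difference equation with constant coefficients. A zero estimate shows that no such equation exists.

Several ingredients have antecedents. The use of a polynomial with consecutive integer zeros to bring the denominators down to $e^{O(n\log s)}$ comes from Fischler \cite{fischler}. Combining the box principle with a truncated Taylor series is a device of Waldschmidt \cite{wald}. Non-vanishing is deduced from a difference equation without rational solutions in \cite[Section 5]{flsz}, in one variable. Our passage to two variables uses a multiplicity argument of the kind familiar from zero estimates on algebraic groups \cite{philippon}, together with the division theorem of Ein and Lazarsfeld \cite{el}.

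Section \ref{prelim} contains the standard tools. In Section \ref{zero} we introduce $F$ and prove the zero estimate. Section \ref{withtau} begins with a general approximation result, Proposition \ref{key}, from which Theorem \ref{general}, Theorem \ref{main} and the corollaries are derived. Theorem \ref{approx} is proved in Section \ref{withq}. The last section says what the method leaves undone.

\section{Nuts and bolts}\label{prelim}
For positive integers $M$ and $S$, put
\begin{equation*}
\delta(M,S):=\prod_{\nu=1}^{S}\operatorname{lcm}\left(1,2,\dots,\lfloor M/\nu\rfloor\right),
\end{equation*}
where an empty least common multiple is $1$. Since $\operatorname{lcm}(1,\dots,x)\leq4^x$,
\begin{equation}\label{deltabound}
\log\delta(M,S)\leq M(1+\log S)\log4.
\end{equation}
The first lemma is of a well-known type.

\begin{lemma}\label{denom}
Let $0\leq a\leq M$, and let $l$ run over $a$ consecutive integers in $[-M,M]$. Let $P(x)$ be either $\frac1{a!}\prod_l(x+l)$, or this polynomial with one factor $x+l$ deleted. Then the coefficients of $1,x,\dots,x^{S-1}$ in $\delta(M,S)P(x)$ are integers. The sum of the absolute values of the coefficients of $P$ is at most $e^{M+1}$.
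\end{lemma}
\begin{proof}
Each coefficient in question is $1/a!$ times a sum of products of the integers $l$, with at most $S$ of them left out. For a prime $p$, such a product has $p$-adic valuation at least $\sum_{k\geq1}\max\{\lfloor a/p^k\rfloor-S,0\}$. This falls short of the valuation of $a!$ by at most $\sum_{k\geq1}\min\{S,\lfloor M/p^k\rfloor\}$, which is the valuation of $\delta(M,S)$. For the last assertion, note that $(M+1)^a/a!\leq e^{M+1}$.
\end{proof}

Next let $X=\mathbb{P}^1\times\mathbb{P}^1\times\mathbb{P}^1$ over $\CC$, with canonical class $K_X$. Note that $-K_X$ is ample. Let $A$ be an ample line bundle on $X$, written additively. Let $\GG\subset H^0(X,A)$ be a non-zero subspace, and let $\fa\subset\OO_X$ be its base ideal, that is, the ideal generated locally by the members of $\GG$. The multiplier ideals $\JJ(\fa^m)$ contain $\fa^m$ and have the following properties, where $P$ is any ample line bundle.
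\begin{itemize}
\item[(a)] Skoda's theorem \cite[Theorem 9.6.21]{laz}: $\JJ(\fa^m)=\fa\,\JJ(\fa^{m-1})$ for $m\geq3$.
\item[(b)] Nadel's vanishing theorem \cite[Section 9.4]{laz}: $H^1\big(X,(K_X+mA+P)\otimes\JJ(\fa^m)\big)=0$ for $m\geq1$.
\item[(c)] The global division theorem \cite{el}, \cite[Theorem 9.6.31]{laz}: for $m\geq4$, every section of $(K_X+mA+P)\otimes\JJ(\fa^m)$ is a sum of products of members of $\GG$ with sections of $K_X+(m-1)A+P$.
\end{itemize}
These facts will be used only through the next lemma.

\begin{lemma}\label{geom}
\textup{(i)} A section of $8A$ whose germ at every point lies in $\fa^4$ is a sum of products $ug$ with $u\in H^0(X,7A)$ and $g\in\GG$.

\textup{(ii)} Let $o$ be an isolated point of the zero set of $\fa$, and let $v$ be a germ at $o$ of a section of $7A$. Then there is $u\in H^0(X,7A)$ such that $u-v$ lies in $\fa^5$ at $o$, and $u$ lies in $\fa^5$ at every other point.
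\end{lemma}
\begin{proof}
For (i), use (c) with $m=4$ and $P=4A-K_X$. For (ii), put $\JJ=\JJ(\fa^7)$. By (a), we have $\fa^7\subset\JJ\subset\fa^5$. Since $o$ is isolated, there is a section of $7A\otimes\OO_X/\JJ$ which equals $v$ at $o$ and is zero elsewhere. It lifts to $H^0(X,7A)$ by (b), with $m=7$ and $P=-K_X$.
\end{proof}

\section{Ramanujan's formula in two variables, and a zero estimate}\label{zero}
Throughout this section $\tau\in\HH$ is fixed. We write $G_m=G_m(\tau)$ for $m\geq1$, and we define $G_{-1}:=1/(4\pi i\tau)$. Put
\begin{equation*}
\Psi(t):=\sum_{l=1}^{\infty}\frac{t^2}{l(l^2-t^2)}=\frac12\sum_{l=1}^{\infty}\left(\frac1{l-t}+\frac1{l+t}-\frac2l\right)
\end{equation*}
and
\begin{equation}\label{defF}
F(t_1,t_2):=\frac{\Psi(t_2)-\Psi(t_1)}2+\frac{\pi}{4i}\cot(\pi t_1)\cot(\pi t_2)-\frac{\pi i(1+\tau^2)}{12\tau}.
\end{equation}
The only singularities of $F$ are simple poles along the lines $t_1\in\Z$ and $t_2\in\Z$. A product of two cotangents also underlies Ramanujan's own approach to \eqref{raman}; see \cite{bs}. For an integer $j\geq0$, let
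\begin{equation*}
H_j(x):=\frac14\sum_{l=0}^{j-1}\left(\frac1{x+l}+\frac1{x+l+1}\right).
\end{equation*}

\begin{lemma}\label{jets}
For integers $j_1,j_2\geq0$ and small $x\neq0$,
\begin{equation*}
F(j_1+x,j_2+\tau x)=\frac{G_{-1}}{x^2}+\sum_{m=1}^{\infty}G_mx^{2m}+H_{j_1}(x)-H_{j_2}(\tau x).
\end{equation*}
\end{lemma}
\begin{proof}
Near $0$ we have $\Psi(x)=\sum_{m\geq1}\zeta(2m+1)x^{2m}$ and $\pi x\cot(\pi x)=\sum_{j\geq0}B_{2j}(2\pi ix)^{2j}/(2j)!$. Hence, for $m\geq-1$, the coefficient of $x^{2m}$ in $\frac{\pi}{4i}\cot(\pi x)\cot(\pi\tau x)$ is the last term of \eqref{raman}. It equals $G_{-1}$ for $m=-1$, and $\pi i(1+\tau^2)/(12\tau)$ for $m=0$. So the case $j_1=j_2=0$ is \eqref{raman}. The general case follows from the periodicity of the cotangent and the telescoping identity
\begin{equation*}
\Psi(t+1)-\Psi(t)=-\frac12\left(\frac1t+\frac1{t+1}\right).\qedhere
\end{equation*}
\end{proof}

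We encode linear combinations of directional derivatives at lattice points by polynomials. Write $j=(j_1,j_2)$ and $y^j=y_1^{j_1}y_2^{j_2}$. For $u=\sum c_{p,j}r^py^j\in\CC[r,y_1,y_2]$ and a family $f=(f_j(x))$ of power series, put
\begin{equation*}
\pr{u}{f}:=\sum_{p,j}c_{p,j}f_j^{(p)}(0).
\end{equation*}
A holomorphic function $W(t_1,t_2)$ is identified with the family $W(j_1+x,j_2+\tau x)$. Multiplying $u$ by $r$ has the effect of differentiating $f$, and multiplying $u$ by $y^k$ has the effect of replacing $f_j$ by $f_{j+k}$. By the Leibniz rule,
\begin{equation}\label{adjoint}
\pr{u}{t_\nu f}=\pr{\theta_\nu u}{f},\qquad\text{where}\quad
\theta_1:=y_1\frac{\partial}{\partial y_1}+\frac{\partial}{\partial r},\quad
\theta_2:=y_2\frac{\partial}{\partial y_2}+\tau\frac{\partial}{\partial r}.
\end{equation}
These two derivations commute, and they raise none of the three partial degrees. Let $o$ be the point $(r,y_1,y_2)=(0,1,1)$. Since $\pr{u}{1}=u(o)$, every polynomial $P(t_1,t_2)$ satisfies
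\begin{equation}\label{polypair}
\pr{u}{P}=\big(P(\theta_1,\theta_2)u\big)(o).
\end{equation}

Now fix integers $1\leq h\leq n$. Let $V_m$ be the space of polynomials of degree at most $mh$ in $r$ and at most $mn$ in each of $y_1,y_2$. Thus $V_m=H^0(X,mA)$ with $A=\OO(h,n,n)$. Put
\begin{equation*}
T:=12n,\qquad B(t):=\frac1{(2T+1)!}\prod_{l=-T}^{T}(t+l).
\end{equation*}
Given $q\in\CC$ and $\vartheta(x)\in x^{-2}\CC[x]$, define, for $0\leq j_1,j_2\leq8n$,
\begin{equation}\label{deff}
f_j(x):=B(j_1+x)B(j_2+\tau x)\big(\vartheta(x)+qH_{j_1}(x)-qH_{j_2}(\tau x)\big).
\end{equation}
These are polynomials, because $x,x+1,\dots,x+j_\nu$ are among the factors of $B(j_\nu+x)$. We write $\Lambda(u):=\pr{u}{f}$ for $u\in V_8$.

\begin{proposition}\label{zeroest}
Suppose that $q\neq0$, and that $g\in V_1$ satisfies
\begin{align}
(\theta_1^a\theta_2^bg)(o)&=0\qquad(0\leq a,b\leq29n),\label{hyp1}\\
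\Lambda(u\,\theta_1^a\theta_2^bg)&=0\qquad(0\leq a,b\leq4n,\ u\in V_7).\label{hyp2}
\end{align}
Then $g=0$.
\end{proposition}

\begin{proof}
Suppose that $g\neq0$. Let $\GG\subset V_1$ be spanned by the $\theta_1^a\theta_2^bg$ with $a,b\leq4n$, and let $\fa$ be its base ideal on $X$. By \eqref{hyp1}, the point $o$ lies in the zero set of $\fa$.

\smallskip
\emph{Step 1. The point $o$ is isolated in the zero set of $\fa$.}

Let $\varphi$ be an irreducible factor of $g$ other than $y_1$ and $y_2$. We claim that $\varphi\nmid\theta_\nu\varphi$ for some $\nu$. Otherwise, by degrees, $\varphi$ is an eigenvector of both $\theta_1$ and $\theta_2$. The operator $\theta_2-\tau\theta_1$ multiplies $r^py^j$ by $j_2-\tau j_1$, and these numbers are distinct for distinct $j$. So $\varphi=\varphi_0(r)y^j$. Applying $\theta_1$, we find that $\varphi_0'$ is a constant multiple of $\varphi_0$. Then $\varphi_0$ is constant, which was excluded. This proves the claim.

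If $\varphi^l$ is the exact power of $\varphi$ dividing $g$, then $l\leq n$, and $\varphi\nmid\theta_\nu^lg$ for this $\nu$. Consequently a general linear combination $g_1$ of the $\theta_1^a\theta_2^bg$ with $a+b\leq n$ has no irreducible factor in common with $g$, except possibly $y_1$ and $y_2$. Remove the powers of $y_1$ and $y_2$ from $g$ and $g_1$, and let $Z$ and $Z_1$ be the closures in $X$ of the resulting divisors of zeros. They have no common component, and their multidegrees are at most $(h,n,n)$. Hence $Z\cdot Z_1$ is an effective $1$-cycle, and
\begin{equation}\label{bezout}
Z\cdot Z_1\cdot A\leq A^3=6hn^2.
\end{equation}

Suppose that the zero set of $\fa$ contains an irreducible curve $\Gamma$ through $o$. Where $y_1y_2\neq0$, the vector fields $\theta_1,\theta_2$ span the kernel of
\begin{equation*}
\omega=dr-\frac{dy_1}{y_1}-\tau\frac{dy_2}{y_2}.
\end{equation*}
The form $\omega$ does not vanish identically on $\Gamma$. If it did, its residues on the normalization of $\Gamma$ would give $\operatorname{ord}y_1+\tau\operatorname{ord}y_2=0$ at every point. As $\tau\notin\R$, the functions $y_1,y_2$, and then $r$, would be constant on $\Gamma$.

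So, near a general point of $\Gamma$, the flows of $\theta_1$ and $\theta_2$ give local coordinates $(z_0,z_1,z_2)$ in which $\Gamma=\{z_1=z_2=0\}$ and $\theta_\nu=\partial/\partial z_\nu$. All members of $\GG$ vanish on $\Gamma$. Therefore $g$ has multiplicity greater than $4n$ along $\Gamma$, and $g_1$ has multiplicity greater than $3n$. A proper intersection multiplicity is at least the product of the multiplicities \cite[Corollary 12.4]{fulton}, so $\Gamma$ occurs at least $9n^2$ times in $Z\cdot Z_1$. Since $A\cdot\Gamma\geq\min\{h,n\}=h$, this contradicts \eqref{bezout}.

\smallskip
\emph{Step 2. A functional equation for $\Lambda$.}

We have $(t-T)B(t+1)=(t+T+1)B(t)$. With $t_1=j_1+x$ and $t_2=j_2+\tau x$, it follows from \eqref{deff} that
\begin{equation}\label{diffeq}
(t_1-T)f_{j+(1,0)}(x)-(t_1+T+1)f_j(x)=qR(t_1,t_2)
\end{equation}
for $0\leq j_1,j_2\leq7n$, where
\begin{equation*}
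R(t_1,t_2):=\frac14(t_1+T+1)B(t_1)B(t_2)\left(\frac1{t_1}+\frac1{t_1+1}\right).
\end{equation*}
This is a polynomial of degree $2T+1$ in each variable. Define
\begin{equation*}
\PP u:=y_1(\theta_1-T)u-(\theta_1+T+1)u,\qquad \rho(u):=\big(R(\theta_1,\theta_2)u\big)(o).
\end{equation*}
By \eqref{adjoint}, \eqref{polypair} and \eqref{diffeq},
\begin{equation}\label{pearson}
\Lambda(\PP u)=q\rho(u)\qquad(u\in V_7).
\end{equation}
The functional $\rho$ is defined on the local ring $\OO_{X,o}$. It vanishes on $\fa_o$, by the Leibniz rule and \eqref{hyp1}, because $4n+2T+1\leq29n$.

Moreover, $\PP$ is a first-order differential operator from $7A$ to $8A$ which is regular on all of $X$. Indeed, $1$ and $y_1$ are sections of $A$, and $\partial_z$ and $z\partial_z$ act regularly on the sheaf $\OO(l)$ on $\mathbb{P}^1$. In the trivialization at infinity, with $\tilde z=1/z$, they become $l\tilde z-\tilde z^2\partial_{\tilde z}$ and $l-\tilde z\partial_{\tilde z}$. Hence, at every point of $X$, the operator $\PP$ takes germs lying in $\fa^5$ to germs lying in $\fa^4$.

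\smallskip
\emph{Step 3. Localization at $o$.}

Let $\Sigma$ be the space of those $u\in V_8$ which lie in $\fa^4$ at every point other than $o$. If $u\in\Sigma$ lies in $\fa^4$ at $o$ as well, then $\Lambda(u)=0$, by Lemma \ref{geom}(i) and \eqref{hyp2}. So there is a linear form $\Lambda_0$ on $\OO_{X,o}/\fa_o^4$ which agrees with $\Lambda$ on $\Sigma$.

Let $v\in\CC[r,y_1,y_2]$ have any degree. By Step 1, we may choose $u\in V_7$ as in Lemma \ref{geom}(ii). Then $\PP u\in\Sigma$ and $\PP u\equiv\PP v\pmod{\fa_o^4}$. Therefore, by \eqref{pearson},
\begin{equation}\label{local}
\Lambda_0(\PP v)=\Lambda(\PP u)=q\rho(u)=q\rho(v).
\end{equation}

\smallskip
\emph{Step 4. The contradiction.}

By Step 1, $\fa_o^4$ contains a power of the maximal ideal. So $\Lambda_0$ is a finite linear combination of the values at $o$ of operators $\partial_r^p(y_1\partial_{y_1})^a(y_2\partial_{y_2})^b$. This means that $\Lambda_0(v)=\pr{v}{\phi}$, where $\phi_j(x)=\phi(j_1,j_2,x)$ is a polynomial in its three arguments. Since \eqref{local} holds for every $v$, the family $\phi$ satisfies \eqref{diffeq} for all $j_1,j_2\geq0$, and hence identically.

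Put $x=0$ and $j_2=T+1$, so that $B(t_2)=1$. The rational function $\psi(t):=\phi(t,T+1,0)/B(t)$ then satisfies
\begin{equation*}
\psi(t+1)-\psi(t)=\frac q4\left(\frac1t+\frac1{t+1}\right).
\end{equation*}
The residues at the finite poles add up to $0$ on the left and to $q/2$ on the right. This contradicts $q\neq0$.
\end{proof}

\section{The first generalization of Theorem \ref{main} with an additional variable $\tau$}\label{withtau}
Both generalizations come from the following result.

\begin{proposition}\label{key}
There is an absolute constant $C_1$ with the following property. Let $K\subset\CC$ be a number field of degree $D$ with ring of integers $\OO_K$, and let $\tau\in K\cap\HH$. Let $s\geq4$ and $I=\{-1,1,2,\dots,s\}$. Suppose that $0<\eta\leq1$ and
\begin{equation}\label{etacond}
Ds\eta^3\geq C_1(\log s)^2.
\end{equation}
Then, for all sufficiently large $Q$, there are no $q\neq0$ and $p_m$ $(m\in I)$ in $\OO_K$ such that
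\begin{equation}\label{good}
|q|\leq Q,\qquad|qG_m-p_m|\leq Q^{-\eta},\qquad|\sigma(q)|\leq Q^{-\eta},\qquad|\sigma(p_m)|\leq Q^{-\eta}
\end{equation}
for all $m\in I$ and all embeddings $\sigma\colon K\to\CC$ other than the inclusion and its complex conjugate.
\end{proposition}

\begin{proof}
Suppose that \eqref{good} has a solution for arbitrarily large $Q$. We use the notation of Section \ref{zero}, with this $q$ and with
\begin{equation*}
h=\lfloor s/4\rfloor,\qquad\vartheta(x)=\sum_{m\in I}p_mx^{2m}.
\end{equation*}
The integer $n$ will tend to infinity with $Q$, while $K,\tau,s$ and $\eta$ stay fixed. The letter $\kappa$ denotes constants which depend only on these fixed data. Put $M=29n$, $S=2s+3$ and $\delta=\delta(M,S)$.

\smallskip
\emph{Step 1. Test functions.}

The function $\widetilde F:=B(t_1)B(t_2)F(t_1,t_2)$ is holomorphic for $|t_1|,|t_2|<T+1$. On the circle $|t|=T+\frac12$ we have $|B(t)|\leq e^{2T+1}$, $\cot(\pi t)=O(1)$ and $\Psi(t)=O(T^2)$. By the maximum principle,
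\begin{equation}\label{Fbound}
|\widetilde F(t_1,t_2)|\leq\kappa e^{5T}\qquad\left(|t_1|,|t_2|\leq T+\tfrac12\right).
\end{equation}
Write $P_{a,b}=\binom{t_1}a\binom{t_2}b$ and $\partial=\partial/\partial t_1+\tau\,\partial/\partial t_2$. We use two kinds of pairs, each made up of a holomorphic function $W$ and a family $W^*$:
\begin{itemize}
\item[(I)] $W=P_{a,b}$ and $W^*=qP_{a,b}$, for $0\leq a,b\leq29n$;
\item[(II)] $W(t)=P_{a,b}(t)\,(\partial^l\widetilde F)(t+k)$ and $W_j^*(x)=P_{a,b}(j_1+x,j_2+\tau x)\,f_{j+k}^{(l)}(x)$, for $0\leq a,b\leq4n$, $0\leq l\leq7h$ and $0\leq k_1,k_2\leq7n$.
\end{itemize}

Let $u$ be a monomial in $V_1$. In case (II), the number $\pr{u}{W}$ involves derivatives of $\widetilde F$ of order at most $8h\leq2s$, at lattice points of $[0,8n]^2$. Comparing Lemma \ref{jets} with \eqref{deff}, we see that in both cases
\begin{equation}\label{forms}
\pr{u}{W}=\gamma+\sum_{m\in I}\gamma_mG_m,\qquad\pr{u}{W^*}=\gamma q+\sum_{m\in I}\gamma_mp_m,
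\end{equation}
with the same coefficients $\gamma,\gamma_m\in K$.

By the Leibniz rule, each of $4\gamma$ and $4\gamma_m$ is a sum of at most $\kappa$ terms. Each term is the product of an integer of size at most $\kappa$, a power $\tau^\nu$ with $0\leq\nu<S$, and at most four coefficients, of order less than $S$, of polynomials of the kind treated in Lemma \ref{denom}. Here multiplication by a term of $H_{j_1+k_1}$ or $H_{j_2+k_2}$ deletes one linear factor from the corresponding $B$. Fix a positive integer $z$ with $z\tau\in\OO_K$, and put $\Delta=4z^S\delta^4$. Then $\Delta\gamma$ and all $\Delta\gamma_m$ lie in $\OO_K$.

We now apply \eqref{deltabound}, Lemma \ref{denom}, and \eqref{Fbound} together with Cauchy's inequality. They give an absolute constant $C_0$ such that, with
\begin{equation*}
w:=C_0n\log s,
\end{equation*}
the following bounds hold for all large $n$, all the above pairs and monomials, and every embedding $\sigma$ of $K$:
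\begin{equation}\label{wbounds}
\Delta\leq e^w,\qquad|\sigma(\gamma)|+\sum_{m\in I}|\sigma(\gamma_m)|\leq e^w,\qquad\max_{|t_1|,|t_2|\leq4n}|W|\leq e^w.
\end{equation}
We choose
\begin{equation*}
n=\left\lfloor\frac{\eta\log Q}{5C_0\log s}\right\rfloor,\qquad N=\left\lceil\frac{15w}{\eta\log2}\right\rceil.
\end{equation*}
For large $Q$ we have $n\geq h$ and $5w\leq\eta\log Q\leq10w$. Hence
\begin{equation}\label{params}
Q^{-\eta}\leq e^{-5w},\qquad2^{-N}Q\leq e^{-5w},\qquad w\leq N\leq22w/\eta.
\end{equation}

\smallskip
\emph{Step 2. The auxiliary polynomial.}

Fix a $\Z$-basis of $\OO_K$. Consider the polynomials $g\in V_1$ whose coefficients lie in $\OO_K$ and have coordinates of absolute value at most $e^{w/2}$. For large $n$, the sum of the absolute values of the coefficients of $\sigma(g)$ is at most $e^w$ for every $\sigma$.

Put $U_{a,b}=(t_1/2n)^a(t_2/2n)^b$. This function is bounded by $1$ at the points $(j_1+x,j_2+\tau x)$ with $0\leq j_1,j_2\leq n$ and $|x|\leq1/(1+|\tau|)$. By Cauchy's inequality, for large $n$,
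\begin{equation}\label{Utriv}
|\pr{g}{U_{a,b}}|\leq e^w\qquad(a,b\geq0).
\end{equation}

More than $\exp(Dhn^2w/2)$ of these polynomials have all their coordinates non-negative. The disc of radius $e^w$ can be covered by at most $(4e^{w+N}+1)^2\leq e^{5N}$ squares of side $e^{-N}/2$. So the vectors $\big(\pr{g}{U_{a,b}}\big)_{0\leq a,b<N}$ fall into at most $\exp(5N^3)$ boxes. Take $C_1=70\cdot22^3C_0^2$. Since $h\geq s/7$, it follows from \eqref{params} and \eqref{etacond} that
\begin{equation*}
5N^3\leq5\cdot22^3C_0^2\,\frac{n^2w(\log s)^2}{\eta^3}\leq\frac{Dhn^2w}2.
\end{equation*}
Two of the polynomials therefore fall into the same box. From now on $g$ denotes their difference. It is non-zero, it satisfies the bounds above, and
\begin{equation}\label{Usmall}
|\pr{g}{U_{a,b}}|\leq e^{-N}\qquad(0\leq a,b<N).
\end{equation}

\smallskip
\emph{Step 3. All the numbers $\pr{g}{W^*}$ vanish.}

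By \eqref{wbounds}, the coefficient of $U_{a,b}$ in the Taylor series of $W$ has absolute value at most $e^w2^{-a-b}$. So \eqref{Utriv} and \eqref{Usmall} give
\begin{equation*}
|\pr{g}{W}|\leq e^w\left(4e^{-N}+8e^w2^{-N}\right)\leq e^{3w}2^{-N}.
\end{equation*}
Put $\xi=\pr{g}{W^*}$, so that $\Delta\xi\in\OO_K$. By \eqref{forms}, \eqref{good}, \eqref{wbounds} and \eqref{params},
\begin{equation*}
|\xi|\leq|q|\,|\pr{g}{W}|+e^{2w}Q^{-\eta}\leq e^{-2w}+e^{-3w}.
\end{equation*}
For the embeddings $\sigma$ occurring in \eqref{good}, we have $|\sigma(\xi)|\leq e^{2w}Q^{-\eta}\leq e^{-3w}$. Thus all conjugates of the algebraic integer $\Delta\xi$ have absolute value less than $1$, and so $\xi=0$.

For the pairs of kind (I), this says that $\big(P_{a,b}(\theta_1,\theta_2)g\big)(o)=0$ for $a,b\leq29n$, which is \eqref{hyp1}. For the pairs of kind (II), it says that $\Lambda\big(r^ly^kP_{a,b}(\theta_1,\theta_2)g\big)=0$ for $a,b\leq4n$ and all monomials $r^ly^k\in V_7$, which is \eqref{hyp2}. Proposition \ref{zeroest} now gives $g=0$, a contradiction.
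\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Let $v_1=1,v_2,\dots,v_{d'}$ be a basis of the $K$-vector space spanned by $1$ and the $G_m$ with $m\in I$. Then $d'\leq d+2$. For $Y>1$, put $\varepsilon=Y^{-2/(Dd')}$, and consider the following inequalities in $(z_1,\dots,z_{d'})\in\OO_K^{d'}$:
\begin{equation*}
|z_1|\leq Y,\qquad|z_1v_l-z_l|\leq\varepsilon\quad(2\leq l\leq d'),\qquad|\sigma(z_l)|\leq\varepsilon\quad(1\leq l\leq d').
\end{equation*}
Here $\sigma$ runs over the embeddings occurring in \eqref{good}. Since $\tau\notin\R$, the inclusion $K\subset\CC$ is a complex place. The inequalities therefore define a symmetric convex body in $(K\otimes\R)^{d'}$ whose volume is a constant times $Y^2\varepsilon^{Dd'-2}=Y^{4/(Dd')}$. By Minkowski's theorem, they have a non-zero solution for all large $Y$. In this solution $z_1\neq0$, since otherwise every $z_l$ would have all its conjugates inside the unit disc.

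Choose a positive integer $b$ and elements $b_{m,l}\in\OO_K$, independent of $Y$, such that $bG_m=\sum_lb_{m,l}v_l$ for $m\in I$. Put
\begin{equation*}
q=bz_1,\qquad p_m=\sum_{l=1}^{d'}b_{m,l}z_l,\qquad Q=bY.
\end{equation*}
The last three quantities in \eqref{good} are $O(\varepsilon)$. So \eqref{good} holds with $\eta=1/(Dd')$ for all large $Y$. By Proposition \ref{key}, this $\eta$ violates \eqref{etacond}. In other words, $D^2d'^{\,3}>s/(C_1(\log s)^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{defG}, we have $G_{2k+1}(i)=2\lambda_k$ for $k\geq0$, and $G_m(i)=0$ for even $m\geq2$. Apply Theorem \ref{general} with $K=\Q(i)$, $\tau=i$ and $2s+1$ in place of $s$. The dimension over $\Q$ is at least the dimension over $K$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{alphabeta}, \ref{rho} and \ref{degree}]
The numbers in Corollary \ref{alphabeta} are $G_m(i\alpha/\pi)$. Adjoin $i\alpha/\pi$ to the given number field, and let $s\to\infty$ in Theorem \ref{general}.

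For Corollary \ref{rho}, take $\tau=e^{2\pi i/3}$ and $K=\Q(\tau)$. Then $-1/\tau=\tau+1$, so that $G_m(\tau)=(1-\tau^{2m})E_m(\tau)$. The first factor vanishes exactly when $3\mid m$, and the second is the series in the statement.

For Corollary \ref{degree}, suppose that all the numbers are algebraic, and let $K$ be the field which they generate. Then $d\leq1$.
\end{proof}

\section{The second generalization of Theorem \ref{main} with an additional parameter $q$}\label{withq}
The only point to attend to is that Proposition \ref{key} also involves $G_{-1}$, which equals $-1/(4\pi)$ when $\tau=i$.

\begin{proof}[Proof of Theorem \ref{approx}]
We use Proposition \ref{key} with $K=\Q(i)$, $\tau=i$ and $2s+1$ in place of $s$. There are then no embeddings $\sigma$ to consider. Let $\eta$ give equality in \eqref{etacond}. Then $\eta\ll(\log s)^{2/3}/s^{1/3}$, and $\eta\leq1/2$ for large $s$.

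Suppose that $\max_{k\leq s}\|q\lambda_k\|\leq q^{-5\eta}$ for arbitrarily large integers $q$. By Dirichlet's theorem, there is an integer $q'$ with $1\leq q'\leq q^{2\eta}$ and $\|q'qG_{-1}\|\leq q^{-2\eta}$. For $1\leq m\leq2s+1$ and large $q$, we also have
\begin{equation*}
\|q'qG_m(i)\|\leq2q'q^{-5\eta}\leq q^{-2\eta}.
\end{equation*}
So \eqref{good} holds with $q'q$ in place of $q$ and with $Q=q^2$. This contradicts Proposition \ref{key}.
\end{proof}

\section{Concluding remarks}\label{cr}
Our results do not show that any specified $\lambda_k$ is irrational. The irrationality of $\lambda_0=7\pi^3/360-\zeta(3)/2$, for instance, is out of their reach. Nor do they prove transcendence, which is expected for every $\lambda_k$. They also say nothing about the series $\sum_{n\geq1}n^{-4k-1}/(e^{2\pi n}-1)$ taken alone, since these cancel in $G_{2k}(i)$.

The exponent $1/3$ comes from Step 2 in the proof of Proposition \ref{key}. There $N^2$ numbers are made smaller than $e^{-N}$, and $N$ grows in proportion to the dimension. It would be interesting to reach the exponent $1/2$ which Fischler obtained for the odd zeta values.

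Finally, we have not been able to treat the squares $\zeta^2(2m+1)$, or the Bessel series which Dixit and Gupta \cite{dg} evaluate in terms of $\zeta(4k-1)$ and $\zeta(4k+1)$. The argument needs a meromorphic function which, like \eqref{defF}, has the numbers in question as Taylor coefficients along a line and changes by a rational function under a full lattice of translations. We know of no such function in either case.

\end{document}
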